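\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{times}
\usepackage{microtype}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Roughness of the phase boundary]
{Roughness of the phase boundary for the white-noise driven Allen--Cahn equation in three dimensions}
\author{Claude}
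\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the equilibrium states of the renormalised stochastic Allen--Cahn equation on $\R^3$, that is, the Gibbs states of the $\Phi^4_3$ model. Without noise the equation has planar fronts, and on a lattice such fronts survive at low temperature.

We prove that in the continuum they are destroyed by noise of any intensity. No Gibbs state has a localised planar interface, and Dobrushin boundary conditions produce zero magnetisation. If the interface is held in place by a gravitational field of strength $g$, then the Fisher information of the local state with respect to vertical shifts is at most $(4\pi\sigma+o(1))/\log(1/g)$, where $\sigma$ is the surface tension. This is the lower bound on the interface width predicted by capillary wave theory, with the predicted constant. The results hold in the whole two-phase region.
\end{abstract}

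\maketitle

\section{Introduction}

This article is concerned with the boundary between the two phases of the equation
\begin{equation}\label{e:AC}
\partial_t u=\Delta u+(C+\infty)u-u^3+\sqrt\eps\,\xi\;,
\end{equation}
in three spatial dimensions. Here $\xi$ is space-time white noise and $\infty$ stands for the counterterms of \cite{Hai14}. In terms of $\phi=\sqrt{2/\eps}\,u$, the equilibrium of \eqref{e:AC} is the $\Phi^4_3$ measure, with formal density
\begin{equation}\label{e:formal}
\exp\Big(-\int \tfrac12|\nabla\phi|^2-\tfrac12(C+\infty)\phi^2+\tfrac\eps8\phi^4\,dx\Big)\;.
\end{equation}
For $C>0$ and small $\eps$ the model has two phases, with magnetisations $\pm m_*\neq0$, see \cite{FSS76,CGW22}.

Equation \eqref{e:AC} is a basic model for phase separation. Hairer and Weber \cite{HW15} proved that on a fixed torus its solutions satisfy a large deviation principle as $\eps\to0$, with a rate function that vanishes on the solutions of the deterministic Allen--Cahn equation. On $\R^3$, the simplest solution of that equation which contains both phases is the planar front $\sqrt C\tanh(\sqrt{C/2}\,x_3)$. We ask whether the front has a counterpart when $\eps>0$ is \emph{fixed}. Is there a Gibbs state which is in the plus phase far above the plane $\{x_3=0\}$ and in the minus phase far below it?

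For the Ising model on $\Z^3$ at low temperature, such states were found by Dobrushin \cite{Dob72}, see also \cite{vB75}. For continuum systems, the capillary wave theory of Buff, Lovett and Stillinger \cite{BLS65} predicts the opposite answer. One adds a ``gravitational'' external field $gx_3$ and replaces the interface by the graph of a function $\ell$ with energy $\int\frac\sigma2|\nabla\ell|^2+m_*g\ell^2$, where $\sigma$ is the surface tension. The height is then Gaussian with
\begin{equation}\label{e:capillary}
\Var\ell(0)\sim\frac{\log(1/g)}{4\pi\sigma}\;,\qquad g\to0\;,
\end{equation}
so that the interface is \emph{rough}. The difficulty is to justify this for the microscopic model. A Mermin--Wagner argument which deforms the whole field pays for the deformation of the bulk phases, and in three dimensions this cost is too large.

We show that the interface is rough for all values of the parameters. Our first main result, Theorem~\ref{thm:main1}, concerns the Gibbs states $\nu$ in a gravitational field, which we level off at the heights $\pm g^{-1/3}$. It states that every smooth local observable $O$ satisfies
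\begin{equation}\label{e:intro}
\Big|\frac{d}{ds}\Big|_{s=0}\nu(O\circ\tau_{se_3})\Big|^2\le\frac{4\pi\sigma+o(1)}{\log(1/g)}\,\Var_\nu(O)\;,
\end{equation}
where $\tau$ denotes translation. The error term depends on $O$ only through the horizontal size of its support. This is the Cram\'er--Rao inequality for a profile that has been shifted by a Gaussian variable with variance \eqref{e:capillary}. In particular, the magnetisation needs a distance at least of order $\sqrt{\log(1/g)}$ to pass from one phase to the other.

Our second main result, Theorem~\ref{thm:main2}, has no external field. It states that, whenever $m_*>0$, \emph{no} Gibbs state has a magnetisation that converges to $\pm m_*$ as $x_3\to\pm\infty$, uniformly in the horizontal variables. Throughout, Gibbs states are limits of measures in which the boundary condition is imposed by an arbitrary bounded external field, see Definition~\ref{def:Gibbs}.

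The proofs never locate the interface. We first hold a spherical droplet of radius $R$ in place by an external field, and we compare the second variations of its free energy under a change of radius and under translations. This expresses the second moment of the correlations along the interface in terms of the surface tension. Since correlations are non-negative, the resulting bound survives in the limit $R\to\infty$. The limiting state is reflection positive and isotropic in the two horizontal directions. Its spectral representation turns the bound on the second moment into the logarithm in \eqref{e:intro}.

Several of these ingredients have a history. The sum rules of Lemma~\ref{le:sum} are rigorous versions, in part as inequalities, of formal identities of Triezenberg and Zwanzig \cite{TZ72} and Wertheim \cite{Wer76}. Their consequences for the instability of liquid--gas interfaces were studied in \cite{Req88}. Comparing a normal variation with translations is a device of Sternberg and Zumbrun \cite{SZ98} in the deterministic theory, and Section~\ref{s:RP} is a quantitative relative of Coleman's theorem \cite{Col73}. To control boundary conditions we combine a Gaussian decomposition with the inequality of Ding, Song and Sun \cite{DSS23}, following an idea of Bauerschmidt and Dagallier \cite{BD24}.

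Delocalisation of interfaces is known for the planar Ising model \cite{Gal72,Aiz80,Hig81} and for many models of two-dimensional height functions, see for example \cite{FS81,MP15} and the survey \cite{BEF86}. For $\Phi^4_3$, the closest earlier result is the surface order large deviation bound of \cite{CGW22}, which does not address fluctuations of the interface. We are not aware of an earlier proof of roughness for a three-dimensional continuum model with two bulk phases.

\subsection{Structure of the article}
Section~\ref{s:states} recalls the construction of the model and proves an estimate on the influence of boundary conditions. Section~\ref{s:RP} contains an abstract inequality for reflection positive fields. The main results are stated and proved in Section~\ref{s:main}.

\section{Gibbs states}\label{s:states}

We fix $\eps>0$ and $C\in\R$, and all constants may depend on them. We write $x=(x',x_3)$ for points of $\R^3$, $B_R$ for the centred ball of radius $R$, and $\CB$ for the space of bounded measurable functions with compact support. The pairing $\int f\phi$ is denoted by $\phi(f)$.

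\subsection{Lattice approximation}

Let $L$ be an even integer and let $\delta$ be a negative power of $2$. Functions on the lattice $(\delta\Z/L\Z)^3$ are identified with piecewise constant functions, and other functions are discretised by averaging over the cells centred at the sites. For $0\le\chi\le1$ and an external field $k$, let $\mu^{\delta,L}_{\chi,k}$ be the probability measure with density
\[
\frac1{Z(\chi,k)}\exp\Big(-\int\tfrac12|\nabla_\delta\phi|^2+\tfrac\eps8\phi^4+\tfrac12\big(c_\delta-C+t(1-\chi)\big)\phi^2-k\phi\Big)\;.
\]
Here $c_\delta$ is the counterterm of \cite[Sec.~1]{BD24} and $t$ is a large constant, fixed in Proposition~\ref{pr:input}. The model agrees with \eqref{e:formal} where $\chi=1$, and it is at high temperature where $\chi=0$. We write $m_{\chi,k}(x)$ for the mean of $\phi(x)$.

We use the following correlation inequalities. They pass from the Ising model to $\mu^{\delta,L}_{\chi,k}$ by the approximation of \cite{SG73}. See \cite[Ch.~4]{GJ87} for the first two items.
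\begin{enumerate}
\item[(I1)] (FKG) Increasing functions are positively correlated. For fixed $\chi$, the measures for finitely many external fields can be coupled so that $\phi_k\le\phi_{\bar k}$ whenever $k\le\bar k$. (Run their Langevin dynamics with the same noise.)
\item[(I2)] (Griffiths, GHS, Lebowitz) For $k\ge0$, all moments are non-negative and increase with $\chi$ and $C$. For $k,\bar k\ge0$, the map $s\mapsto m_{\chi,k+s\bar k}(x)$ is concave on $[0,\infty)$. For $k=0$, the fourth cumulants are non-positive.
\item[(I3)] (\cite[Thm~1.1]{DSS23}) For arbitrary $k$ and for $\bar k\ge0$,
\[
m_{\chi,k+\bar k}-m_{\chi,k-\bar k}\le2m_{\chi,\bar k}\;.
\]
In particular, the covariance of $\phi(x)$ and $\phi(z)$ is largest for $k=0$.
\end{enumerate}
We also need a reflection inequality of the type used in \cite{vB75,MM77}. Its proof is the argument of Ellis and Monroe \cite{EM75}.

\begin{lemma}\label{le:reflection}
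Let $\chi$ be even and let $k,\bar k$ be odd in $x_3$. If $0\le k\le\bar k$ on $\{0<x_3<L/2\}$, then $0\le m_{\chi,k}\le m_{\chi,\bar k}$ on this set.
\end{lemma}

\begin{proof}
For $x$ in the upper half, set $p_x=\phi(x)-\phi(x',-x_3)$ and $q_x=\phi(x)+\phi(x',-x_3)$. On the two fixed planes set $q_x=\phi(x)$. The field $k$ couples only to $p$, and $m_{\chi,k}(x)=\frac12\E p_x$. It therefore suffices to show $\Cov(p_x,p_z)\ge0$ whenever $k\ge0$ on the upper half.

Take an independent copy $(\tilde p,\tilde q)$ and use the variables
\[
(v_1,v_2,v_3,v_4)=(p+\tilde p,\;p-\tilde p,\;q+\tilde q,\;\tilde q-q)\;.
\]
The logarithm of the joint density consists of terms that are even in each variable, of nearest neighbour products $v_i(x)v_i(z)$, of linear terms $v_1(x)$, and of products $(v_1v_2v_3v_4)(x)$. The last three kinds have non-negative coefficients. Expanding their exponential shows that every monomial has non-negative expectation. We conclude since $2\Cov(p_x,p_z)=\E\,v_2(x)v_2(z)$.
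\end{proof}

The next statement collects what we use from the construction of the model.

\begin{proposition}\label{pr:input}
If $t$ is sufficiently large, then the following holds.
\begin{enumerate}
\item For every $A$ there is $M(A)$ such that $|m_{\chi,k}|\le M(A)$ for all $L$, all $\chi$, all $|k|\le A$, and all $\delta\le\delta_0(L,A)$.
\item The two-point function $G$ of $\mu^{\delta,L}_{0,0}$ satisfies $\int(1+|x|^2)G(x)\,dx\lesssim1$, uniformly in $\delta$ and $L$.
\item For smooth and compactly supported $\chi$, the measures $\mu^{\delta,L}_{\chi,0}$ converge as $\delta\to0$ and then $L\to\infty$. The limit $\mu_{\chi,0}$ depends covariantly on $\chi$ under Euclidean motions.
\end{enumerate}
\end{proposition}

\begin{proof}
By (I1) and (I2), $|m_{\chi,k}|$ is bounded by the constant $m_{1,A}$. As $\delta\to0$, this converges to the mean of the stationary solution on the torus with a constant forcing \cite{HM18,GH21}. The latter is bounded uniformly in $L$ by the local estimate \cite[Thm~2.1]{MW20}, which is deterministic and allows a constant to be added to the noise. This gives (1).

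For (2), let $G_s$ be the two-point function with $t$ replaced by $s$, and set $a(s)=\int G_s$ and $v(s)=\int|x|^2G_s$, with $|x|$ the periodic distance. By \cite[Prop.~4.1]{BD24}, both $a(t)$ and $\int_t^\infty(a(s)-s^{-1})_+\,ds$ are bounded uniformly in $\delta$ and $L$. The Lebowitz inequality gives $-\partial_sG_s\le G_s\star G_s$. Since $G_s$ is even, this implies $-v'\le2av$. On a fixed lattice $s^2v(s)\to6$ as $s\to\infty$, so that
\[
t^2v(t)\le6\exp\Big(2\int_t^\infty\big(a(s)-s^{-1}\big)\,ds\Big)\lesssim1\;.
\]

Part (3) is the classical construction with weak coupling boundary conditions \cite{FO76,SS76}. For our approximation it is obtained as follows. The measures $\mu^{\delta,L}_{0,0}$ converge to the periodic $\Phi^4_3$ measure as $\delta\to0$ \cite{HM18,CGW22}. As $L\to\infty$, these converge to the unique high temperature measure $\mu_{0,0}$ on $\R^3$, which is Euclidean invariant \cite{FO76,DHYZ25}. By the decomposition of $\phi$ in \cite{GH21}, whose bounds are uniform in $\delta$ and $L$, the Wick square converges jointly with $\phi$ and is the limit of the recentred squares of mollifications of $\phi$. Finally, by (I2) the logarithm of $\mu_{0,0}^{\delta,L}(\exp(t\,{:}\phi^2{:}(\chi)))$ is at most $t\|\chi\|_{L^1}$ times the mean of ${:}\phi^2{:}$ in the model with $\chi=1$ and with $C+t$ in place of $C$. This mean is bounded by \cite{GH21}. The densities are therefore uniformly integrable, and the limit is proportional to $\exp(\frac t2{:}\phi^2{:}(\chi))\,\mu_{0,0}$.
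\end{proof}

\subsection{Infinite volume}

The derivative of $\log Z(\chi,k)$ with respect to $k$ is the magnetisation. Hence, for $|k|\le A$, $f\in\CB$ and small $\delta$,
\begin{equation}\label{e:exp}
\log\mu^{\delta,L}_{\chi,k}\big(e^{\phi(f)}\big)\le M(A+\|f\|_\infty)\,\|f\|_{L^1}\;,
\end{equation}
and the left hand side is Lipschitz continuous in $L^1$ on uniformly bounded sets of $f$. Convergence of measures will mean convergence of the Laplace transforms for all $f\in\CB$. By \eqref{e:exp}, families with uniformly bounded external fields are precompact. Convergence implies convergence of moments and is preserved by tilting with $e^{\phi(f)}$.

By (I2), the Laplace transform of $\mu_{\chi,0}$ at $f\ge0$ increases with $\chi$. The limit
\[
\mu=\lim_{\chi\uparrow1}\mu_{\chi,0}
\]
therefore exists along any cutoffs that equal $1$ on larger and larger balls, and it does not depend on their choice. The measure $\mu$ is Euclidean invariant, even, and reflection positive. For $k\in\CB$ we set
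\[
F(k)=\log\mu\big(e^{\phi(k)}\big)\;,\qquad\mu_k=e^{\phi(k)-F(k)}\mu\;,
\]
and we denote the magnetisation of $\mu_k$ by $m_k\in L^\infty$.

\begin{definition}\label{def:Gibbs}
Let $b\colon\R^3\to\R$ be bounded. A Gibbs state with external field $b$ is a limit of measures $\mu_{k_n}$, where the $k_n\in\CB$ are uniformly bounded and $k_n=b$ on $B_n$.
\end{definition}

The FKG and GHS inequalities and Lemma~\ref{le:reflection} carry over to these limits. In particular, the covariance of each limit is given by a non-negative measure $\Cov(dx,dz)$. We write $\preceq$ for stochastic domination. Recall that two ordered measures with the same magnetisation on an open set agree on that set.

A \emph{smooth observable} in an open set $U$ is a function $O=\Psi(\phi(f_1),\dots,\phi(f_n))$, where $f_i\in C_c^\infty(U)$ and $\Psi$ is smooth with bounded gradient. For $f_O=\sum_i\|\partial_i\Psi\|_\infty|f_i|$, both functions $\phi(f_O)\pm O$ are increasing. The FKG inequality then gives
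\begin{equation}\label{e:Newman}
\begin{aligned}
|\Cov(O,\bar O)|&\le\Cov(\phi(f_O),\phi(f_{\bar O}))\;,\\
|\Cov(O,\phi(f))|&\le\Cov(\phi(f_O),\phi(|f|))\;.
\end{aligned}
\end{equation}

For a constant $h>0$, the measures $\mu_{h\one_V}$ increase with $V$. Their limit $\mu^h$ as $V\uparrow\R^3$ is Euclidean invariant and reflection positive. We denote its magnetisation by $m(h)$ and its tilt by $e^{\phi(k)}$ by $\mu^h_k$. The spontaneous magnetisation is $m_*=\lim_{h\downarrow0}m(h)$.

\begin{lemma}\label{le:screen}
If the $k_n\in\CB$ are non-negative, uniformly bounded and vanish on $B_n$, then $\mu^h_{k_n}\to\mu^h$.
\end{lemma}

\begin{proof}
Let $f\ge0$. Concavity in $h$ gives $\Cov_{\mu^h}(\phi(f),\phi(\one_V))\le M(h)\|f\|_{L^1}/h$ for every bounded $V$. Using concavity once more,
\[
0\le\mu^h_{k_n}(\phi(f))-\mu^h(\phi(f))\le\Cov_{\mu^h}(\phi(f),\phi(k_n))\to0\;.
\]
The claim follows since $\mu^h\preceq\mu^h_{k_n}$.
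\end{proof}

\subsection{Influence of boundary conditions}

For a lattice model with bounded spins, the next lemma would follow by counting the bonds across $\partial V$. That bound is not uniform in $\delta$. We instead condition on a noisy observation of $\phi$ outside $V$, which puts the outside at high temperature. We write $[k,\bar k]$ for the function that equals $k$ on $V$ and $\bar k$ on $V^c$.

\begin{lemma}\label{le:local}
For every $A$ there is $C_A$ such that the following holds for every ball or box $V$ and all $k,\bar k\in\CB$ bounded by $A$. First,
\begin{equation}\label{e:area}
\big|F(k)+F(\bar k)-F([k,\bar k])-F([\bar k,k])\big|\le C_A|\partial V|\;.
\end{equation}
Second, let $\ell\ge1$, let $V_\ell$ be the set of points of $V^c$ within distance $\ell$ of $V$, and set
\begin{equation}\label{e:defd}
d=2m_{|k|\vee|\bar k|}-\sgn(x_3)\,(m_k+m_{\bar k})\ge0\;.
\end{equation}
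Then
\begin{equation}\label{e:cut}
\int_V(\bar k-k)(m_k-m_{\bar k})\le C_A\Big(\frac{|\partial V|}\ell+\int_{V_\ell}\big(|k-\bar k|+d\big)\Big)\;.
\end{equation}
\end{lemma}

\begin{proof}
It suffices to prove the bounds on the lattice, with constants independent of $\delta$, $L$ and $\chi$. Let $\phi_k$ have law $\mu^{\delta,L}_{\chi,k}$, let $\zeta$ be an independent white noise on the lattice, and set
\[
y_k=k+t\chi\phi_k+\sqrt{t\chi}\,\zeta\;.
\]
By Bayes' formula, the law of $\phi_k$ given that $y_k=y$ on $V^c$ is $\mu^{\delta,L}_{\chi\one_V,[k,y]}$. Define
\[
U(y)=\log\frac{Z(\chi\one_V,[k,y])}{Z(\chi\one_V,[\bar k,y])}\;,\qquad\Theta=\E U(y_k)-\E U(y_{\bar k})\;.
\]
With $f=(k-\bar k)\one_V$, and conditioning on the restrictions to $V^c$, we have
\[
\E\big(e^{-\phi_k(f)}\,\big|\,y_k\big)=e^{-U(y_k)}\;,\qquad\E\big(e^{\phi_{\bar k}(f)}\,\big|\,y_{\bar k}\big)=e^{U(y_{\bar k})}\;.
\]
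We apply Jensen's inequality to these identities, once after and once before averaging over $y$. This gives
\begin{equation}\label{e:Jensen}
\begin{aligned}
F(k)+F(\bar k)-F([k,\bar k])-F([\bar k,k])&\le\Theta\;,\\
\int_V(\bar k-k)(m_k-m_{\bar k})&\le-\Theta\;.
\end{aligned}
\end{equation}

Next we bound the gradient of $U$. At $z\in V^c$ it is a difference of two magnetisations. By (I1) and (I3),
\[
|\nabla U(y)(z)|\le m_{\chi\one_V,[A,y]}(z)-m_{\chi\one_V,[-A,y]}(z)\le2m_{\chi\one_V,A\one_V}(z)\;,
\]
uniformly in $y$. To estimate the right hand side, couple the measures $\mu^{\delta,L}_{\chi\one_V,\pm A\one_V}$ monotonically. Form the corresponding observations $y^+\ge y^-$ with the same $\zeta$. They are supported in $V$, and the conditional laws given these observations are $\mu^{\delta,L}_{0,y^\pm}$. For $\chi=0$, (I3) bounds the covariance in any external field by $G$. Therefore
\[
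2m_{\chi\one_V,A\one_V}(z)\le\int_VG(z-x)\,\E(y^+-y^-)(x)\,dx\le2\big(A+tM(A)\big)\Gamma(z)\;,
\]
where $\Gamma=G\star\one_V$. Since $|(V+x)\setminus V|\lesssim|x|\,|\partial V|$, Proposition~\ref{pr:input}(2) yields
\[
\Gamma\lesssim1\;,\qquad\int_{V^c}\Gamma\lesssim|\partial V|\;,\qquad\int_{V^c\setminus V_\ell}\Gamma\lesssim\frac{|\partial V|}\ell\;.
\]

Finally, use the coupling of (I1) for the four fields $k$, $\bar k$ and $\pm(|k|\vee|\bar k|)$. Both $\phi_k$ and $\phi_{\bar k}$ lie between the two extreme configurations. Comparing them with the upper one where $x_3>0$ and with the lower one where $x_3<0$ gives $\E|\phi_k-\phi_{\bar k}|\le d\le4M(A)$. Hence
\[
|\Theta|\lesssim\int_{V^c}\Gamma\;\E|y_k-y_{\bar k}|\le\int_{V^c}\Gamma\,\big(|k-\bar k|+t\,d\big)\;.
\]
Together with \eqref{e:Jensen}, this proves \eqref{e:cut} and one of the two inequalities in \eqref{e:area}. The other one follows on replacing $(k,\bar k)$ by $([k,\bar k],[\bar k,k])$.
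\end{proof}

We define the \emph{surface tension} as the free energy per unit area of a large droplet in which the external field has been reversed:
\begin{equation}\label{e:sigma}
\sigma(h)=\limsup_{R\to\infty}\frac{-\log\mu^h\big(e^{-2h\phi(\one_{B_R})}\big)}{4\pi R^2}\;,\qquad\sigma=\limsup_{h\downarrow0}\sigma(h)\;.
\end{equation}

\begin{corollary}\label{co:bulk}
One has $|\log\mu^h(e^{-2h\phi(\one_{B_R})})|\lesssim R^2$ uniformly in $h\le1$, so that $\sigma$ is finite. Furthermore, for every box $V$, every $k\in\CB$ bounded by $A$, and $\eta\in(0,1]$,
\begin{align}
\int_Vm_k&\ge m_*|V|-C_A\eta^{-1}|\partial V|&&\text{if $k\ge2\eta$ on $V$,}\label{e:lower}\\
\int_Vm_k&\le m(2\eta)|V|+C_A\eta^{-1}|\partial V|&&\text{if $k\le\eta$ on $V$.}\label{e:upper}
\end{align}
\end{corollary}

\begin{proof}
Let $B$ be a large ball. By \eqref{e:area}, the difference $F(h\one_B-2h\one_{B_R})-F(h\one_B)$ equals $F(-h\one_{B_R})-F(h\one_{B_R})=0$ up to an error $O(R^2)$. Letting $B\uparrow\R^3$ gives the first claim.

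For \eqref{e:lower} we may assume by monotonicity that $k=2\eta$ on $V$. Convexity of $F$ and \eqref{e:area} give
\begin{align*}
\eta\int_Vm_k\ge F(k)-F(k-\eta\one_V)&\ge F(\eta\one_B+\eta\one_V)-F(\eta\one_B)-C_A|\partial V|\\
&\ge\eta\int_Vm_{\eta\one_B}-C_A|\partial V|\;,
\end{align*}
and we let $B\uparrow\R^3$. For \eqref{e:upper} we assume $k=\eta$ on $V$ and compare $F(k+\eta\one_V)-F(k)$ with $F(2\eta\one_V)-F(\eta\one_V)\le\eta\,m(2\eta)|V|$ in the same way.
\end{proof}

\section{Reflection positive fields in the plane}\label{s:RP}

In this section $\nu$ is any law of a random distribution on $\R^2\times\R$ which is invariant under the isometries of $\R^2$ and reflection positive with respect to $x_1\mapsto-x_1$. We set $\tau_y\phi=\phi(\cdot+y)$ and, for square integrable $Y$ and $\bar Y$,
\[
C_{Y\bar Y}(y)=\Cov(Y,\bar Y\circ\tau_y)\;,\qquad y\in\R^2\;.
\]
The following inequality is the source of the logarithm in \eqref{e:intro}.

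\begin{theorem}\label{thm:RP}
Let $O,X\in L^2(\nu)$ depend only on the field in $\{|x'|\le r\}$ and be invariant under the orthogonal group of $\R^2$. Assume that $C_{OO}$, $C_{OX}$ and $C_{XX}$ are continuous, and that their suprema over the squares of the unit lattice are absolutely summable. Then, for every $a>3r$,
\[
\Big(\int_{|y|>a}C_{OX}(y)\,dy\Big)^2\le\frac{\pi\Var(O)}{2\log(a/3r)}\int_{|y|>a}|y|^2\,C_{XX}(y)\,dy\;.
\]
\end{theorem}

We first derive a K\"all\'en--Lehmann representation in terms of the modified Bessel function $K_0$.

\begin{lemma}\label{le:KL}
There is a measure $\varrho$ on $(0,\infty)$, with values in the positive semidefinite $2\times2$ matrices, such that for $Y,\bar Y\in\{O,X\}$ and $|y|>2r$,
\[
C_{Y\bar Y}(y)=\int K_0(m|y|)\,\varrho_{Y\bar Y}(dm)\;.
\]
\end{lemma}

\begin{proof}
Let $Y$ be a centred linear combination of $O$ and $X$. The function $\gamma(s)=\int C_{YY}(s,u)\,du$ is continuous and integrable. For $s_i>r$ and $\alpha_i\in\R$, apply reflection positivity to
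\[
T^{-1/2}\sum_i\alpha_i\int_0^TY\circ\tau_{(s_i,u)}\,du
\]
and let $T\to\infty$. This gives $\sum\alpha_i\alpha_j\gamma(s_i+s_j)\ge0$. By Widder's theorem \cite[Ch.~VI]{Wid41}, there is a unique non-negative measure $\tilde\varrho$ on $\R$ with $\gamma(s)=\int e^{-ms}\tilde\varrho(dm)$ for $s>2r$. It is carried by $(0,\infty)$ because $\gamma$ is integrable.

Set $\varrho_{YY}(dm)=\frac m\pi\tilde\varrho(dm)$. Since $\int K_0(m\sqrt{s^2+u^2})\,du=\frac\pi me^{-ms}$, the radial functions $C_{YY}$ and $\int K_0(m|\cdot|)\varrho_{YY}(dm)$ have the same integrals $\gamma(s)$ over the lines at distance $s>2r$ from the origin. Abel's formula
\[
\int_{|y|>a}C(y)\,dy=2\int_a^\infty\frac{s\,\gamma(s)}{\sqrt{s^2-a^2}}\,ds
\]
holds for both of them, so they agree for $|y|>2r$. By uniqueness, $\varrho_{YY}$ is a quadratic form in $Y$, and the claim follows by polarisation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:RP}]
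The function $q(z)=zK_1(z)=\int_z^\infty wK_0(w)\,dw$ is positive and decreasing. The recurrence relations for Bessel functions give $K_0'=-K_1$ and
\[
\int_z^\infty w^3K_0(w)\,dw=z^3K_1(z)+2z^2K_0(z)+4q(z)\ge4q(z)\;.
\]
In particular $K_0(3rm)\ge\int_{3r}^aq(ms)\,\frac{ds}s\ge q(ma)\log(a/3r)$. Lemma~\ref{le:KL} now yields
\begin{align*}
\int_{|y|>a}C_{OX}&=2\pi\int m^{-2}q(ma)\,\varrho_{OX}(dm)\;,\\
\int_{|y|>a}|y|^2C_{XX}&\ge8\pi\int m^{-4}q(ma)\,\varrho_{XX}(dm)\;,\\
\Var(O)\ge C_{OO}(3re_1)&\ge\log(a/3r)\int q(ma)\,\varrho_{OO}(dm)\;.
\end{align*}
Since $\varrho$ is positive semidefinite, the claim follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{Roughness of the interface}\label{s:main}

Fix a smooth odd function $\beta$ such that $\beta(s)=s$ for $|s|\le\frac12$, $\beta'>0$ on $(-1,1)$, and $\beta(s)=1$ for $s\ge1$. For $g\in(0,1)$ we set
\[
W=g^{-1/3}\;,\qquad h=g^{2/3}\;,\qquad b(s)=b_g(s)=h\,\beta(s/W)\;.
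\]
The external field $b(x_3)$ equals $gx_3$ for $|x_3|\le W/2$, and it equals $\pm h$ outside of the slab $S=\{|x_3|<W\}$. By \eqref{e:lower} and symmetry, it forces the plus phase above $S$ and the minus phase below $S$. The cutoff is chosen so that $W\to\infty$ and $hW\to0$. We write $M=M(1)$.

We approximate the planar interface by spheres that touch the plane from below. For $R>W$ set
\[
\rho(x)=|x+Re_3|\;,\qquad n(x)=\frac{x+Re_3}{\rho(x)}\;,\qquad b_R=b(\rho-R)\;,
\]
and similarly $b_R'=b'(\rho-R)$ and $b_R''=b''(\rho-R)$. The function $k_R=b_R-h$ is smooth and compactly supported, and it decreases to $b-h$ as $R\to\infty$. Hence the measures $\nu_R=\mu^h_{k_R}$ decrease to a limit $\nu^+$.

Any other family $\bar k_R\in\CB$ with $b-h\le\bar k_R\le0$ that decreases to $b-h$ has the same limit. Indeed, $\bar k_R\le\bar k_R\vee k_{R_0}$ and the right hand side converges to $k_{R_0}$ in $L^1$, so that one limit dominates the other, and the roles can be exchanged. It follows that $\nu^+$ is invariant under horizontal isometries. Like each $\nu_R$, it is reflection positive with respect to $x_1\mapsto-x_1$.

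Let $\theta\ge0$ be a smooth radial function on $\R^2$ with integral $1$ and support in the unit disc. We set
\[
X=\phi\big(\theta(x')\,b'(x_3)\big)\;.
\]
By translation invariance, there is a measure $c\ge0$ on $\R^2$ such that, for all $w\ge0$,
\[
\iint w(x',z')\,b'(x_3)\,b'(z_3)\Cov_{\nu^+}(dx,dz)=\iint w(x',x'+y)\,dx'\,c(dy)\;.
\]
In the notation of Section~\ref{s:RP}, we have $C_{XX}=\theta\star\theta\star c$.

\begin{lemma}[Sum rules]\label{le:sum}
Set $\sigma_g=\sigma(h)+4MhW$. Then
\begin{equation}\label{e:sum}
\nu^+(X)=0\;,\qquad\int c(dy)\lesssim g\;,\qquad\int|y|^2\,c(dy)\le4\sigma_g\;.
\end{equation}
Furthermore, for every smooth observable $O$ in $S$,
\begin{equation}\label{e:Ward}
\frac d{ds}\Big|_{s=0}\nu^+(O\circ\tau_{se_3})=\int_{\R^2}C_{OX}(y)\,dy\;.
\end{equation}
\end{lemma}

\begin{proof}
Throughout the proof $g$ is fixed and $R\to\infty$. We write $m_R$, $\Var_R$ and $\Cov_R$ for the magnetisation, variance and covariance of $\nu_R$.

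\smallskip
\emph{Step 1: an identity for the droplet.} Let $\Phi(R)=\log\mu^h(e^{\phi(k_R)})$. By \eqref{e:exp} we may differentiate under the expectation, which gives
\[
\Phi'(R)=-\int b_R'm_R\;,\qquad\Phi''(R)=\int b_R''m_R+\Var_R\phi(b_R')\;.
\]
Since $\mu^h$ is translation invariant, $\log\mu^h(e^{\phi(k_R(\cdot+y))})$ does not depend on $y\in\R^3$. Its Laplacian at $y=0$ is
\begin{equation}\label{e:Laplace}
0=\int\Big(b_R''+\frac2\rho\,b_R'\Big)m_R+\sum_{i=1}^3\Var_R\phi(n_ib_R')\;.
\end{equation}
We subtract this from the formula for $\Phi''$ and use $1-n\cdot\bar n=\frac12|n-\bar n|^2$ for unit vectors. We find that the non-negative quantity
\[
\Sigma(R)=\frac12\iint|n(x)-n(z)|^2\,b_R'(x)\,b_R'(z)\Cov_R(dx,dz)
\]
satisfies
\begin{equation}\label{e:identity}
\Sigma(R)=\Phi''(R)-\frac2R\Phi'(R)+\int\Big(\frac2\rho-\frac2R\Big)b_R'm_R\;.
\end{equation}
As $|m_R|\le M$ and $\int b'=2h$, the last term is bounded in absolute value by $16\pi MhW+o(1)$.

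\smallskip
\emph{Step 2: the surface tension.} The $L^1$ distance between $k_R$ and $-2h\one_{\{\rho<R\}}$ is at most $8\pi hW(R+W)^2$. By Corollary~\ref{co:bulk} and \eqref{e:sigma},
\begin{equation}\label{e:Phi}
\Phi(R)=O(R^2)\;,\qquad\limsup_{R\to\infty}\frac{-\Phi(R)}{4\pi R^2}\le\sigma(h)+2MhW\;.
\end{equation}
Let $s\in\R$ be such that $\Phi''-2\Phi'/R\ge8\pi s$ for all large $R$. Such numbers exist by \eqref{e:identity}, because $\Sigma\ge0$. The function $R^{-2}\Phi'(R)+8\pi s/R$ is then eventually non-decreasing. Its limit must be $0$, since otherwise $|\Phi|$ would grow at least like $R^3$. This shows that
\begin{equation}\label{e:force}
R^{-2}\Phi'(R)\to0\;,
\end{equation}
and that $\Phi'(R)\le-8\pi sR$ for large $R$. By \eqref{e:Phi} we conclude that $s\le\sigma(h)+2MhW$. Returning to \eqref{e:identity}, we obtain
\begin{equation}\label{e:liminf}
\liminf_{R\to\infty}\Sigma(R)\le8\pi\sigma_g\;.
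\end{equation}
From now on $R$ runs through a sequence that realises this lower limit. By \eqref{e:Laplace} we also have
\begin{equation}\label{e:zeroth}
\frac{\Var_R\phi(b_R')}{4\pi R^2}=\frac1{4\pi R^2}\Big(\Sigma(R)-\int\Delta b_R\,m_R\Big)\le M\|\beta''\|_{L^1}\,g+o(1)\;.
\end{equation}

\smallskip
\emph{Step 3: the planar limit.} Define $\theta_R(n)=\theta(Rn')\one_{\{n_3>0\}}$ on the unit sphere. Its average over the sphere is $(1+o(1))/(4\pi R^2)$. The measure $\nu_R$ is invariant under rotations about $-Re_3$. Inserting the factor $\theta_R(n(x))$ into the integrals that define $\Phi'(R)$, $\Var_R\phi(b'_R)$ and $\Sigma(R)$ therefore multiplies them by this average. In particular,
\begin{equation}\label{e:second}
\iint\theta_R(n(x))\,R^2|n(x)-n(z)|^2\,b_R'(x)\,b_R'(z)\Cov_R(dx,dz)=\frac{\Sigma(R)}{2\pi}+o(1)\;.
\end{equation}
The functions $\theta_R(n(x))b_R'(x)$ have uniformly bounded supports and converge uniformly to $\theta(x')b'(x_3)$. Moreover $R|n(x)-n(z)|\to|x'-z'|$ and $b_R'(z)\to b'(z_3)$ locally uniformly, and the non-negative measures $\Cov_R$ converge vaguely to $\Cov_{\nu^+}$. The first claim in \eqref{e:sum} thus follows from \eqref{e:force}. The other two follow by lower semicontinuity from \eqref{e:zeroth}, and from \eqref{e:second} and \eqref{e:liminf}.

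\smallskip
\emph{Step 4: proof of \eqref{e:Ward}.} Translation invariance of $\mu^h$ gives
\[
\frac d{ds}\Big|_{s=0}\nu_R(O\circ\tau_{se_3})=\Cov_R\big(O,\phi(n_3b_R')\big)\;.
\]
The left hand side is the expectation of $-\sum_i\partial_i\Psi\cdot\phi(\partial_3f_i)$, so it converges to the left hand side of \eqref{e:Ward}. On the right hand side, $n_3b_R'$ converges to $b'(x_3)$ locally uniformly. It remains to check that nothing is lost at infinity.

The support of $f_O$ is a compact subset of $S$, on which $b'$ is bounded from below. Hence $f_O\lesssim\tilde\theta_R(n)\,b_R'$ for large $R$, where $\tilde\theta$ is a dilation of $\theta$ with sufficiently large support, and \eqref{e:second} also holds for $\tilde\theta$. For $x$ and $z$ in the support of $b_R'$ we have $R|n(x)-n(z)|\ge|x-z|-2W$. By \eqref{e:Newman} and \eqref{e:second}, we obtain for large $N$
\[
\big|\Cov_R\big(O,\phi(n_3b_R'\one_{B_N^c})\big)\big|\le\Cov_R\big(\phi(f_O),\phi(b_R'\one_{B_N^c})\big)\lesssim N^{-2}\;,
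\]
uniformly in $R$. The implicit constant depends on $g$ and $O$, which is harmless here. We let $R\to\infty$ and then $N\to\infty$. Since $\int\theta(x'-y)\,dy=1$, the limit is the right hand side of \eqref{e:Ward}.
\end{proof}

The first identity in \eqref{e:sum} says that the external field exerts no net force on the interface. This implies uniqueness.

\begin{lemma}\label{le:unique}
Every Gibbs state with external field $b_g$ agrees with $\nu^+$ on $S$. Its magnetisation on $S$ is an odd function $\bar m_g$ of $x_3$.
\end{lemma}

\begin{proof}
Let $\nu=\lim\mu_{p_n}$ with $|p_n|\le A$ and $p_n=b$ on $B_n$. Fix $R$ and let $U_n$ be the part of the support of $p_n$ that lies outside of $B_n$. For large $n$ we have $p_n\le h+k_R+A\one_{U_n}$, so that $\mu_{p_n}\preceq\mu^h_{k_R+A\one_{U_n}}$. Lemma~\ref{le:screen} gives $\nu\preceq\nu_R$, and hence $\nu\preceq\nu^+$.

The map $\phi(x)\mapsto-\phi(x',-x_3)$ reverses the order and preserves the set of Gibbs states with field $b$. Writing $\nu^-$ for the image of $\nu^+$, we obtain $\nu^-\preceq\nu\preceq\nu^+$. By \eqref{e:sum}, $\nu^-(X)=-\nu^+(X)=0$. Since $b'>0$ on $S$ and $\nu^\pm$ are horizontally invariant, their magnetisations agree on $S$. Thus all three measures agree on $S$.
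\end{proof}

We can now prove the first main result.

\begin{theorem}\label{thm:main1}
Let $\eps>0$, $C\in\R$ and $r\ge1$, and let $\sigma<\infty$ be the surface tension \eqref{e:sigma}. There is a function $\omega_r$ with $\omega_r(g)\to0$ as $g\to0$ such that the following holds for small $g$. For every Gibbs state $\nu$ with external field $b_g$ and every smooth observable $O$ in $\{|x'|<r,\ |x_3|<g^{-1/3}\}$,
\[
\Big|\frac d{ds}\Big|_{s=0}\nu(O\circ\tau_{se_3})\Big|^2\le\frac{4\pi\sigma+\omega_r(g)}{\log(1/g)}\,\Var_\nu(O)\;.
\]
\end{theorem}

\begin{proof}
By Lemma~\ref{le:unique} we may take $\nu=\nu^+$, and by \eqref{e:Ward} we have to bound $\int C_{OX}$. Averaging $O$ over the orthogonal group of $\R^2$ does not change this integral and does not increase the variance, so we replace $O$ by its average. By \eqref{e:Newman}, the continuous functions $|C_{OO}|$, $|C_{OX}|$ and $C_{XX}$ are bounded by the convolution of the finite measure $c$ with a bounded function of compact support. Hence Theorem~\ref{thm:RP} applies.

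Let $a>3r$. Since $C_{XX}=\theta\star\theta\star c$ and $\theta\star\theta$ is supported in the disc of radius $2$, \eqref{e:sum} gives
\[
\int_{|y|>a}|y|^2C_{XX}\le4\sigma_g\Big(\frac a{a-2}\Big)^2\;.
\]
For the remaining region we use the Cauchy--Schwarz inequality and $C_{XX}\ge0$:
\[
\Big(\int_{|y|\le a}C_{OX}\Big)^2\le\Var(O)\Var\Big(\int_{|y|\le a}X\circ\tau_y\,dy\Big)\le\pi a^2\Var(O)\int c(dy)\;.
\]
Combining these bounds with Theorem~\ref{thm:RP} and \eqref{e:sum}, we obtain
\[
\Big|\int C_{OX}\Big|\le\sqrt{\Var(O)}\,\bigg(\frac a{a-2}\sqrt{\frac{2\pi\sigma_g}{\log(a/3r)}}+C'a\sqrt g\bigg)\;,
\]
with $C'$ independent of $O$ and $g$. We choose $a=g^{-1/2}/\log(1/g)$. The last term is then of order $1/\log(1/g)$, while $\log(a/3r)\sim\frac12\log(1/g)$. Since $hW=g^{1/3}$, we have $\limsup_{g\to0}\sigma_g=\sigma$, and the claim follows.
\end{proof}

\begin{corollary}\label{co:Dobrushin}
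For all $\eps>0$ and $C\in\R$, the following holds.
\begin{enumerate}
\item For every even $f\in C_c^\infty((-1,1))$, small $g$ and $|s|\le g^{-1/3}-1$,
\[
|(f\star\bar m_g)(s)|\le\frac{C_f|s|}{\sqrt{\log(1/g)}}\;.
\]
\item Every limit as $g\to0$ of Gibbs states with external field $b_g$ is invariant under all translations of $\R^3$.
\item (Dobrushin boundary conditions.) Let the $k_n\in\CB$ be uniformly bounded, odd in $x_3$, non-negative on $\{x_3>0\}$, and zero on $B_n$. Then every limit of the measures $\mu_{k_n}$ has zero magnetisation.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), apply Theorem~\ref{thm:main1} to the vertical translates of $\phi(\theta\otimes f)$. Their variances are bounded by \eqref{e:exp}, and $(f\star\bar m_g)(0)=0$. For (2), apply it to the translates of a bounded smooth observable, and recall that $\nu^+$ is horizontally invariant. For (3), Lemma~\ref{le:reflection} gives $0\le m_{k_n}\le m_{k_n+b\one_{B_n}}$ on the upper half space. By Lemma~\ref{le:unique}, the limiting magnetisation therefore lies between $0$ and $\bar m_g$ on the upper half of $S$. We let $g\to0$ and use (1).
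\end{proof}

It remains to treat boundary conditions without any symmetry. We compare a hypothetical interface state with a state in which the interface is weakly attracted to the plane $\{x_3=0\}$. By \eqref{e:cut}, the attraction can only make the interface sharper. By Corollary~\ref{co:Dobrushin}, the attracted interface is not sharp.

\begin{theorem}\label{thm:main2}
Let $\eps>0$ and $C\in\R$ be such that $m_*>0$. There is no Gibbs state $\nu$ with zero external field whose magnetisation $m_\nu$ satisfies
\begin{equation}\label{e:front}
\lim_{x_3\to\pm\infty}\ \sup_{x'\in\R^2}\Big|\int_{x+[0,1]^3}m_\nu\;\mp\;m_*\Big|=0\;.
\end{equation}
\end{theorem}

\begin{proof}
Assume that $\nu=\lim\mu_{k_n}$ satisfies \eqref{e:front}, where $|k_n|\le A$ for some $A\ge1$ and $k_n=0$ on $B_n$. Write $s=\sgn(x_3)$. Choose an integer $H\ge1$ such that the integral of $s\,m_\nu$ over every cube $x+[0,1]^3$ in $\{|x_3|\ge H\}$ is at least $m_*/2$. By Corollary~\ref{co:Dobrushin}(1), the uniformly bounded functions $\bar m_g$ converge weakly to $0$. We can therefore fix $g$ so small that $H+1\le W/2$ and $\int_H^{H+1}\bar m_g\le m_*/4$.

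We use integer parameters $n,D,N,K,\ell$, which are sent to infinity in this order, with $N$ a multiple of $\ell$. We write $o(1)$ for terms that vanish once the limits in $n$, $D$ and $N$ have been taken. Implicit constants depend only on $A$. Set $Q=[-D,D]^2$ and
\[
P=Q\times\{H\le|x_3|\le H+1\}\;,\qquad T=Q\times\{N\le|x_3|\le2N\}\;,
\]
and consider the external fields
\[
k=k_n\;,\qquad\bar k=s\,\Big(g\one_P+\frac KN\one_T\Big)\;,\qquad k^+=|k|\vee|\bar k|\;.
\]
For large $N$ we have $0\le\bar k\le b_g\one_{B_R}$ on the upper half space, for all large $R$. Lemmas~\ref{le:reflection} and~\ref{le:unique} then give $\int_Ps\,m_{\bar k}\le\int_Ps\,\bar m_g\le|P|\,m_*/4$. Since $|P|=2|Q|$, it follows that
\begin{equation}\label{e:gain}
\int_Ps\,(m_k-m_{\bar k})\ge|Q|\,\big(m_*/2+o(1)\big)\;.
\end{equation}

On $T$, all of these states are close to a pure phase. Apply \eqref{e:upper} with $\eta=N^{-1/2}$ to $k^+$, and \eqref{e:lower} with $\eta=K/2N$ to $\pm\bar k$, on each of the two components of $T$. Together with \eqref{e:front}, this gives
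\begin{equation}\label{e:T}
\begin{gathered}
\frac1{|T|}\int_Tm_{k^+}\le m_*+o(1)\;,\qquad\frac1{|T|}\int_Ts\,m_k=m_*+o(1)\;,\\
\frac1{|T|}\int_Ts\,m_{\bar k}\ge m_*-O(K^{-1})\;.
\end{gathered}
\end{equation}
The function $d$ of \eqref{e:defd} thus has average at most $O(K^{-1})+o(1)$ over $T$. Hence there is $j\in[N,2N-\ell]$ such that the same bound holds for its average over $Q\times\{j\le|x_3|\le j+\ell\}$.

We apply \eqref{e:cut} to $V=Q\times[-j,j]$. The lateral parts of $\partial V$ and $V_\ell$ are of size $o(1)|Q|$, and $k=0$ on $V\cup V_\ell$ for large $n$. We obtain
\[
g\int_Ps\,(m_k-m_{\bar k})+\frac KN\int_{T\cap V}s\,(m_k-m_{\bar k})\lesssim|Q|\Big(\frac1\ell+\frac\ell K+o(1)\Big)\;.
\]
Both $s\,m_{\bar k}$ and $s\,m_k$ are bounded from above by $m_{k^+}$. By \eqref{e:T} and $|T|=2N|Q|$, the second term on the left is therefore at least
\[
-\frac KN\int_T(m_{k^+}-s\,m_k)=-o(1)\,|Q|\;.
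\]
Inserting \eqref{e:gain} and dividing by $|Q|$, we arrive at $g\,m_*\lesssim\ell^{-1}+\ell/K$. Letting $K\to\infty$ and then $\ell\to\infty$ contradicts $m_*>0$.
\end{proof}

\begin{remark}
Since $\mu$ is rotation invariant, Theorem~\ref{thm:main2} excludes planar interfaces of every orientation. The correlation inequalities and Lemma~\ref{le:local} also hold for the Ising model on $\Z^3$, where the conclusion is false. What fails there are \eqref{e:Laplace} and \eqref{e:Ward}, which require continuous translations.
\end{remark}

\begin{remark}
Theorem~\ref{thm:main1} is one half of the prediction \eqref{e:capillary}: we do not prove a matching upper bound on the width. We also do not prove that \emph{every} Gibbs state is translation invariant. States without the asymptotic behaviour \eqref{e:front} are covered only under the symmetry assumption of Corollary~\ref{co:Dobrushin}(3).
\end{remark}

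\end{document}
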